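\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\bc}{\mathbf c}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\Ad}{\operatorname{Ad}}
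\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Eu}{\mathrm{Eu}}
\newcommand{\git}{/\!\!/}

\begin{document}

\title[Character Sheaves on Symmetric Varieties]{Character Sheaves on Symmetric Varieties and Affine Hecke Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the character sheaves on every complex reductive symmetric variety in terms of biorbital sheaves and affine Hecke algebras, and we give a closed formula for the Hecke parameters. The classification extends to double cosets for two commuting involutions and to twisted equivariance.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper, we describe the supports and the local systems of all character sheaves on a symmetric variety. On a reductive group, Lusztig \cite{L1,L2} obtains every character sheaf as the IC-extension of a local system made from a cuspidal datum and a representation of a relative Weyl group. Over $\C$, character sheaves are the simple equivariant perverse sheaves with nilpotent singular support \cite{MV,Gi}, and Ginzburg \cite{Gi} carried the notion over to symmetric varieties. The problem of describing them there was taken up by Grojnowski \cite{Gro} and Henderson \cite{He}; see also \cite{L3,Sh}. As far as we know, it has been solved only for special varieties, such as $GL(2N)/Sp(2N)$, and it has remained open for one as basic as $GL(N)/O(N)$.

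Recent progress has concerned the tangent space of the symmetric variety. There, nearby cycles produce character sheaves of full support from finite Hecke algebras with parameters $\pm1$ \cite{Gr,GVX}, and all character sheaves are known for the classical pairs, by a counting argument \cite{CVX,VX}. For all graded Lie algebras there are uniform constructions of the cuspidal character sheaves \cite{LTVX} and of the \emph{biorbital} ones, meaning those with nilpotent support \cite{Li}.

Our setting is a connected complex reductive group $G$ with commuting involutions $\theta_1,\theta_2$, open subgroups $K_i\subset G^{\theta_i}$, and an invariant linear form $\chi$ on the Lie algebra of $K=K_1\times K_2$. A character sheaf is a simple $\chi$-twisted $K$-equivariant perverse sheaf on $G$ with nilpotent singular support. The symmetric variety $G/K_2$ is the case $\theta_1=\theta_2$, $K_1=K_2$, $\chi=0$. Our main result, Theorem~\ref{thm-main}, is a bijection:
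\[
\bigsqcup_{\bc}\ \Irr\cH_\bc\ \longrightarrow\ \{\text{character sheaves}\},\qquad \cE\mapsto \IC(Y_\bc,\cM(\cE)).
\]
Here $\bc$ runs over a finite set of data, each consisting of a coset of a torus and a biorbital sheaf on its slice. The variety $Y_\bc$ and the local system $\cM(\cE)$ are explicit. The algebra $\cH_\bc$ is a twisted extended affine Hecke algebra, whose parameters are given by formula \eqref{eq-q}. They are $\pm1$ when $\chi=0$, and they can vary continuously with $\chi$. The proof does not use the classification of symmetric pairs.

Biorbital sheaves are an input to the theorem, as cuspidal pairs are in \cite{L1}. For $\chi=0$ they are described in \cite{Li}, and listed for the classical pairs in \cite{CVX,VX}. We do not tabulate them for $\chi\ne0$. Likewise, we construct the cocycle which twists $\cH_\bc$, but we evaluate it only in examples.

The proof has two parts. First, we show that nilpotence of the singular support can be tested in codimension one over the invariant theory quotient. This is a Hartogs argument, similar to one used by Losev \cite{Lo} for rational Cherednik algebras. Second, we solve the problem in codimension one. Deriving Hecke relations from slices of rank one, and keeping only the reflections with a nontrivial relation, is a technique of \cite{Gr,GVX}, where the relevant orbit is a whole quadric. In our case it is an arbitrary orbit on a quadric. We treat it with the familiar $\mathfrak{sl}(2)$ generated by a quadratic form and its Laplacian (cf.\ \cite{LS}), together with a $D$-module form of the classical fact that waves on a sphere refocus at the antipode.

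Section~\ref{sec-prelim} recalls the geometry of the double cosets and constructs the local systems $\cM(\cE)$. Section~\ref{sec-statement} states the rank one result, Theorem~\ref{thm-rank-one}, and then the main theorem. Section~\ref{sec-examples} contains examples, including the full list for $GL(N)/O(N)$. The auxiliary statements of Sections~\ref{sec-prelim} and~\ref{sec-statement} are proved in Section~\ref{sec-proofs}. The two theorems are proved in Sections~\ref{sec-rank-one} and~\ref{sec-main}.

\section{Preliminaries}\label{sec-prelim}

\subsection{Admissible sheaves}
Let $K$ be a complex reductive group, possibly disconnected, and let $\chi\in(\fk^*)^K$. Subgroups of $K$ are always given the restriction of $\chi$. By a \emph{sheaf} on a smooth $K$-variety we mean a regular holonomic algebraic $D$-module with a compatible algebraic $K$-action, such that the vector field of $\xi\in\fk$ acts as the derivative of the $K$-action plus $\chi(\xi)$. A \emph{local system} on a $K$-variety is a sheaf which is a vector bundle. Our sign convention is that parallel transport along the path $\exp(t\xi)x$, $0\le t\le1$, equals $e^{\chi(\xi)}$ times the action of $\exp(\xi)$.

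By the Riemann--Hilbert correspondence, sheaves are perverse sheaves, equivariant under a covering group of $K$ on which $e^\chi$ is defined. We use this to work with them in the classical topology. Local systems on a single orbit are representations of the stabilizer with differential $-\chi$. They therefore form a semisimple category with finitely many simple objects.

Let $Z$ be a smooth affine $K$-variety, with quotient map $p:Z\to Z\git K$. We call a covector \emph{null} if the closure of its $K$-orbit in $T^*Z$ meets the zero section. Equivalently, it is a zero of every invariant function on $T^*Z$ which is homogeneous of positive degree along the fibers. A sheaf is \emph{admissible} if its singular support consists of null covectors. It is admissible \emph{over} a subset of $Z\git K$ if this holds above that subset. These notions are unchanged when $K$ is replaced by an open subgroup.

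\begin{lemma}\label{lem-coherent}
A sheaf $F$ on $Z$ is admissible if and only if every $K$-isotypic component of $\Gamma(Z,F)$ is finitely generated over $\cO(Z)^K$.
\end{lemma}

\begin{prop}\label{prop-purity}
Let $\cM$ be a local system on a smooth, locally closed, $K$-stable subvariety $Y\subset Z$. Suppose that each component of $Y$ has dense image in one irreducible closed subset $B\subset Z\git K$. If $\IC(Y,\cM)$ is admissible over $B\setminus B_2$, where $B_2\subset B$ is closed of codimension at least two, then it is admissible.
\end{prop}

Both statements are proved in Section~\ref{subsec-proof-purity}.

\subsection{Double cosets and slices}
From now on $G,\theta_i,K_i,K,\chi$ are as in the introduction. An element $k=(k_1,k_2)\in K$ acts on $G$ by $k\cdot g=k_1gk_2^{-1}$, and on $\fg$ by $ky=\Ad(k_1)y$. Let $\fg=\fk_i\oplus\fp_i$ be the eigenspace decomposition for $\theta_i$. Let $A\subset G$ be maximal among the tori on which both involutions act by inversion. For $s\in A$, let $\fg_s$ be the fixed subalgebra of the semisimple automorphism $\Ad(s^2)\theta_2\theta_1$. It is reductive, and $\theta_1$ makes it a symmetric Lie algebra:
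\[
\fg_s=\fk_s\oplus\fp_s,\qquad \fk_s=\fk_1\cap\Ad(s)\fk_2,\qquad \fp_s=\fp_1\cap\Ad(s)\fp_2 .
\]
The stabilizer $K_s$ of $s$ has Lie algebra $\fk_s$, and $\fa=\operatorname{Lie}A$ is a Cartan subspace of $\fp_s$. We use freely the results of \cite{KR} on $\fp_s$: conjugacy of Cartan subspaces, finiteness of the number of nilpotent orbits, and existence of normal $\mathfrak{sl}(2)$-triples. We also need the following two facts.

\begin{enumerate}
\item[(S1)] The map $p:A\to G\git K$ is finite and surjective, and the closed orbits are exactly those which meet $A$.
\item[(S2)] Let $s\in A$, and let $U\subset\fp_s$ be the preimage of a small neighborhood of the origin of $\fp_s\git K_s$. Then $[k,y]\mapsto k\cdot\exp(y)s$ maps $K\times^{K_s}U$ biholomorphically onto the preimage of a neighborhood of $p(s)$.
\end{enumerate}

For $K_i=G^{\theta_i}$, fact (S1) is due to Helminck and Schwarz \cite{HS}, and to Richardson \cite{R} when $\theta_1=\theta_2$. The general case follows, because $G\git K$ is irreducible and finite over their quotient. The map in (S2) is \'etale along the zero section, and sends it isomorphically onto a closed orbit. So (S2) is the holomorphic form of Luna's fundamental lemma \cite{Lu,Sn}. We call $U$ the \emph{slice} at $s$. A sheaf on $G$ is admissible over the image of $U$ if and only if its restriction to $U$ is admissible for $K_s$.

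It follows that every element of $G$ is conjugate to some $\exp(e)s$, with $s\in A$ and $e\in\fp_s$ nilpotent, and that for two such elements:
\begin{equation}\label{eq-jordan}
k\cdot\exp(e)s=\exp(e')s'\quad\Longrightarrow\quad k\cdot s=s',\ \ k\fg_s=\fg_{s'},\ \ ke=e'.
\end{equation}
We identify $T^*G$ with $G\times\fg$ by right translations and a nondegenerate form invariant under $G,\theta_1,\theta_2$. Let $\cN\subset\fg$ be the nilpotent cone. A \emph{character sheaf} is a simple sheaf on $G$ with singular support in $G\times\cN$.

\begin{lemma}\label{lem-null}
A sheaf on $G$ is admissible if and only if its singular support lies in $G\times\cN$.
\end{lemma}

The proof is in Section~\ref{subsec-proof-null}.

\subsection{Layers and walls}
The automorphisms $\Ad(s^2)\theta_2\theta_1$, $s\in A$, are simultaneously diagonalizable. Their eigenvalues are functions $\beta=\pm\alpha^2$ on $A$, with $\alpha$ a character. A \emph{layer} is a connected component of an intersection of sets $\{\beta=1\}$; we include $A$ itself. There are finitely many layers. For a layer $S$, let $S^\circ\subset S$ be the complement of the smaller layers. The sets $S^\circ$ partition $A$, and $\fg_s$ is constant on each of them. We denote its value by $\fg_S=\fk_S\oplus\fp_S$, and we write:
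\[
\fp_S=\fz_S\oplus\fq_S,\qquad \fz_S=\fp_S\cap Z(\fg_S),\qquad \fq_S=\fp_S\cap[\fg_S,\fg_S].
\]
Then $S=\exp(\fz_S)s$ for any $s\in S$. Let $\cN_S=\cN\cap\fq_S$.

Let $N_S\subset K$ be the stabilizer of $S$, and let $K_S$ be its pointwise stabilizer. The group $N_S/K_S$ is finite by (S1). If $s\in S^\circ$ and $k\cdot s\in S'^\circ$, then $k\fz_S=\fz_{S'}$, and so $k\cdot S=S'$. In particular, $K_S\subset K_s\subset N_S$ for $s\in S^\circ$, and $K_s=K_S$ on a dense Zariski open subset.

A \emph{wall} of $S$ is a layer $H\subset S$ of codimension one. The union of the walls is $S\setminus S^\circ$. We put:
\[
d_H=\dim\fp_H-\dim\fp_S=\tfrac12(\dim\fg_H-\dim\fg_S)\ge1 .
\]

\subsection{Biorbital data and their local systems}\label{subsec-data}
A \emph{datum} is a triple $\bc=(S,O,\cL)$, where $S$ is a layer, $O\subset\cN_S$ is a $K_S$-orbit, and $\cL$ is an irreducible local system on the $K_S$-variety $O$. It is \emph{biorbital} if the sheaf $\IC(O,\cL)$ on $\fq_S$ is admissible. By \eqref{eq-commuting} below, this means that $\IC(O,\cL)$ has nilpotent singular support. Two data are conjugate if an element of $K$ carries one to the other.

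Let $N_\bc\subset N_S$ be the stabilizer of $O$ and of the class of $\cL$, and let $W_\bc=N_\bc/K_S$. Consider the group of pairs $(k,\phi)$, where $k\in N_\bc$ and $\phi$ is a horizontal automorphism of the bundle $\cL$ which covers the action of $k$ on $O$ and conjugates the action of each $l\in K_S$ into that of $klk^{-1}$. Dividing by the evident copy of $K_S$ gives a central extension:
\[
1\to\C^*\to\widehat W_\bc\to W_\bc\to1,\qquad z\mapsto(1,z^{-1}).
\]
A \emph{twisted local system} on $S^\circ$ is an ordinary local system $\cE$ with an action of the discrete group $\widehat W_\bc$, such that $z\in\C^*$ acts by the scalar $z$. For such $\cE$, the group $N_\bc$ acts on $\cE\boxtimes\cL$, with $k$ acting by $(k,\phi)\otimes\phi$. We obtain a local system on the source of the map:
\begin{equation}\label{eq-cover}
K\times^{N_\bc}(S^\circ\times O)\longrightarrow Y_\bc:=K\cdot\exp(O)S^\circ,\qquad [k,s,e]\mapsto k\cdot\exp(e)s .
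\end{equation}
We define $\cM(\cE)$ to be its direct image. Let $N_{S,O}\subset N_S$ be the stabilizer of $O$.

\begin{lemma}\label{lem-clifford}
\textup{(i)} The set $Y_\bc$ is smooth and locally closed, and \eqref{eq-cover} is a finite covering. If $Y_\bc$ meets $Y_{\bc'}$, then $(S,O)$ and $(S',O')$ are conjugate.

\textup{(ii)} The functor $\cE\mapsto\cM(\cE)$ is fully faithful. The category of local systems on $Y_\bc$ is the direct sum of the images of these functors, as $\cL$ runs over the irreducible local systems on $O$ up to $N_{S,O}$-conjugacy.
\end{lemma}

This is proved in Section~\ref{subsec-proof-clifford}.

\section{Statement of the main theorem}\label{sec-statement}

In this section, $\bc=(S,O,\cL)$ denotes a biorbital datum.

\subsection{The parameter of a wall}\label{subsec-wall}
Let $H$ be a wall of $S$. Put $V=\fq_H$ and $n=\dim V$. The Killing form of $[\fg_H,\fg_H]$ gives a nondegenerate $K_H$-invariant quadratic form $Q$ on $V$. The space $\fz_S\cap V$ is a line, spanned by an element with integer eigenvalues on $\fg_H$. So it contains a vector $a$ with $Q(a)=1$. The centralizers of $a$ in $\fg_H$ and $K_H$ are $\fg_S$ and $K_S$, and we have:
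\begin{equation}\label{eq-dim}
\fz_S=\fz_H\oplus\C a,\qquad n=1+\dim\fq_S+d_H\ge2 .
\end{equation}
The group $(N_\bc\cap K_H)/K_S$ acts faithfully on $\C a$ by signs. Let $w_H\in\{1,2\}$ be its order. If $w_H=2$, its generator is a reflection $s_H\in W_\bc$.

We now repeat Section~\ref{subsec-data} with $(V,K_H,\C^*a)$ in place of $(G,K,S^\circ)$. A twisted local system $\cE$ on $\C^*a$ gives a local system $\cM_H(\cE)$ on $Y_H=K_H(\C^*a+O)$, and a sheaf on $V$:
\[
F_H(\cE)=\IC(Y_H,\cM_H(\cE)).
\]
Let $\gamma$ be the counterclockwise monodromy of $\cE$. If $w_H=2$ and $\hat s_H\in\widehat W_\bc$ is a lift of $s_H$, let $T$ be parallel transport along a counterclockwise half-turn, followed by $\hat s_H$. Then $T^2$ is a constant multiple of $\gamma$. Thus $\cE$ is the same as a finite-dimensional module over $\C[\gamma^{\pm1}]$ if $w_H=1$, and over $\C[T^{\pm1}]$ if $w_H=2$.

Let $R=K_H(a+O)\cong K_H\times^{K_S}O$. This is a single orbit, and $\cL$ induces an irreducible local system $\cL_R$ on it. Fix $x\in R$.

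\begin{lemma}\label{lem-triple}
There is an $\mathfrak{sl}(2)$-triple $(e,h,f)$, with $e,f\in V$ and $h\in\fk_H$, such that $[f,x-e]=0$ and $\dim K_He=\dim R$.
\end{lemma}

The lemma is an analogue of Katsylo's construction of sections of sheets \cite{Ka}; we prove it in Section~\ref{subsec-proof-triple}. Our rank one result is as follows.

\begin{thm}\label{thm-rank-one}
Let $(e,h,f)$ be as in Lemma~\ref{lem-triple}.

\textup{(i)} The element $\epsilon=\exp(\pi ih)\in K_H$ fixes $x$. Let $\varepsilon=\pm1$ be an eigenvalue of $\epsilon$ on the fiber of $\cL_R$ at $x$, and set:
\begin{equation}\label{eq-q}
q_H=(-1)^{n+1}\,\varepsilon\, e^{\pi i\chi(h)} .
\end{equation}
Up to inversion, $q_H$ does not depend on the choices.

\textup{(ii)} If $q_H=1$, then $F_H(\cE)$ is admissible if and only if $\gamma=(-1)^{d_H}$ on $\cE$.

\textup{(iii)} If $q_H\ne1$, then $w_H=2$, and there is a unique lift $\hat s_H$ with the following property: for every $\cE$, the sheaf $F_H(\cE)$ is admissible if and only if $(T-1)(T+q_H)=0$ on $\cE$.
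\end{thm}

We make the choices so that $q_H$ is constant on $W_\bc$-orbits of walls. We call $H$ \emph{active} if $q_H\ne1$.

\subsection{The algebra \texorpdfstring{$\cH_\bc$}{H}}\label{subsec-algebra}
Let $\widetilde S\to S$ be the universal cover, a complex affine space. Let $\widetilde W_\bc$ be the group of all lifts of elements of $W_\bc$ to $\widetilde S$. The preimage $E\subset\widetilde S$ of the maximal compact subgroup of $A$ is a real form of $\widetilde S$. It is $\widetilde W_\bc$-stable, because $k\cdot s=s'$ implies $k_1s^4k_1^{-1}=s'^4$ for $s,s'\in A$. Thus $\widetilde W_\bc$ is a crystallographic group acting on $E$. The walls lift to the complexification of a periodic hyperplane arrangement in $E$.

Fix a basepoint in $E$ off these hyperplanes, with image $s_0\in S^\circ$. Let $\widehat B_\bc$ be the $\widehat W_\bc$-equivariant fundamental group of $S^\circ$. Its elements are pairs consisting of $\hat w\in\widehat W_\bc$ and a homotopy class of paths from $s_0$ to $w^{-1}s_0$. Such a pair acts on $\cE_{s_0}$ by parallel transport followed by $\hat w$. This identifies twisted local systems with finite-dimensional representations of $\widehat B_\bc$ on which $z\in\C^*$ acts by $z$.

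A path from $s_0$ to a point near a general point of a wall $H$ turns $\gamma$ into an element $\gamma_H\in\widehat B_\bc$. If $H$ is active, it also turns the operator $T$ of Theorem~\ref{thm-rank-one}(iii) into an element $T_H\in\widehat B_\bc$. Other paths give conjugate elements. We define $\cH_\bc$ to be the group algebra of $\widehat B_\bc$, with the central $\C^*$ identified with the scalars, modulo the relations:
\begin{equation}\label{eq-relations}
(T_H-1)(T_H+q_H)=0\quad(H\text{ active}),\qquad\quad \gamma_H=(-1)^{d_H}\quad(H\text{ not active}).
\end{equation}

Each hyperplane above an active wall is the mirror of a reflection in $\widetilde W_\bc$, and the set of these hyperplanes is $\widetilde W_\bc$-stable. By \cite[Ch.~V, \S3]{B}, the reflections generate an affine Weyl group $W^0_\bc$ with exactly these mirrors, and:
\[
\widetilde W_\bc=W_\bc^0\rtimes\Gamma_\bc ,
\]
where $\Gamma_\bc$ is the stabilizer of the chamber containing the basepoint. Let $\cH(W^0_\bc,q)$ be the Iwahori--Hecke algebra of $W^0_\bc$, with quadratic relations $(T_j-1)(T_j+q_j)=0$, where $q_j$ is the parameter of the $j$-th face of this chamber.

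\subsection{Statement of the theorem}
We write $\Irr\cH_\bc$ for the set of isomorphism classes of finite-dimensional simple modules.

\begin{thm}\label{thm-main}
\textup{(i)} Let $\bc$ be a biorbital datum and let $\cE$ be a twisted local system on $S^\circ$. Then $\IC(Y_\bc,\cM(\cE))$ has nilpotent singular support if and only if $\cE$ is an $\cH_\bc$-module.

\textup{(ii)} As $\bc$ runs over the biorbital data up to conjugacy, the assignment $\cE\mapsto\IC(Y_\bc,\cM(\cE))$ is a bijection from $\bigsqcup_\bc\Irr\cH_\bc$ to the set of isomorphism classes of character sheaves.

\textup{(iii)} There is a $2$-cocycle $\kappa$ on $\Gamma_\bc$ such that:
\[
\cH_\bc\cong\cH(W_\bc^0,q)\rtimes\C[\Gamma_\bc,\kappa],
\]
where $\Gamma_\bc$ acts by permuting the generators $T_j$.
\end{thm}

If $\chi=0$, then \eqref{eq-q} shows that every active wall has $q_H=-1$, so that all the quadratic relations read $(T_j-1)^2=0$.

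\section{Examples}\label{sec-examples}

\subsection{Full support}\label{subsec-full}
The character sheaves supported on all of $G$ come from $S=A$. Here $\fq_A=0$, every datum is biorbital, and $\cL$ is an irreducible representation of $K_A$ with differential $-\chi$. For a wall $H$ we have $n=d_H+1$, and $R$ is the whole quadric $Q=1$.

The number $\varepsilon e^{\pi i\chi(h)}$ is an eigenvalue of the monodromy of $\cL_R$ along a loop. If $d_H\ge2$, the quadric is simply connected, and so $q_H=(-1)^{d_H}$. If $d_H=1$, then $V$ generates a copy of $\mathfrak{sl}(2)$, the element $\epsilon$ is the image of $-1\in SL(2)$, and $q_H=-\varepsilon e^{\pi i\chi(h)}$. For $\chi=0$ this agrees with the rule found in \cite{GVX} for the tangent space.

For instance, let $G=SL(2)$ and $K_1=K_2=SO(2)$. Let $c_1,c_2$ be the values of $\chi$ on the two copies of a generating cocharacter of $SO(2)$. Then $K_A=\{\pm1\}$, and $\cL$ is a sign $\varepsilon$. The group $W_\bc$ acts freely on $A^\circ$, and the quotient is a line with two punctures. At the corresponding walls the stabilizers are $\{(k,k)\}$ and $\{(k,k^{-1})\}$. So $\cH_\bc$ has two generators $T_\pm$, subject only to:
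\[
(T_\pm-1)(T_\pm+q_\pm)=0,\qquad q_\pm=-\varepsilon e^{\pi i(c_1\pm c_2)} .
\]
Its two-dimensional simple modules are monodromy representations of Gauss hypergeometric equations.

\subsection{The variety \texorpdfstring{$GL(N)/O(N)$}{GL(N)/O(N)}}
Let $G=GL(N)$, $K_1=K_2=O(N)$ and $\chi=0$. A \emph{multisegment} $\fm$ is a finite multiset of pairs $(z,\ell)\in\C^*\times\Z_{>0}$, and $|\fm|$ is the sum of the numbers $\ell$. It is \emph{aperiodic} if it never contains both $(z,\ell)$ and $(-z,\ell)$.

\begin{cor}
The character sheaves on $GL(N)/O(N)$ are parametrized by the triples of multisegments $(\fm_+,\fm_-,\fm)$ such that $\fm_+$ and $\fm_-$ are aperiodic and $|\fm_+|+|\fm_-|+2|\fm|=N$. The support of the sheaf is the closure of the set of invertible symmetric matrices with $|\fm|$ Jordan blocks of size two and $N-2|\fm|$ of size one, all with distinct eigenvalues.
\end{cor}

\begin{proof}
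Up to conjugacy, $S$ consists of the matrices which are scalars $s_i$ on blocks of sizes $m_i$. Then $K_S=\prod O(m_i)$, and $\fq_S$ is the sum of the spaces of traceless symmetric matrices of sizes $m_i$. By the classification in \cite[Theorem~4.1]{CVX}, such a space carries no biorbital sheaf if $m_i\ge3$. If $m_i=2$, the nilpotent cone is a pair of lines, and the only simple biorbital sheaf is the sum of their constant sheaves. If $m_i=1$, there are the two characters of $O(1)$. So a biorbital datum consists of $r_+$ and $r_-$ blocks of size one, according to the character, and $r$ blocks of size two.

The group $W_\bc$ consists of sign changes and permutations of blocks of the same kind. These act on $\cL$, so the extension $\widehat W_\bc$ splits. In the coordinates $t_i=s_i^2$, the quotient $S^\circ/W_\bc$ is the space of configurations in $\C^*$ of points of three colors.

At a wall where two blocks of sizes $(1,1)$, $(1,2)$ or $(2,2)$ merge, $d_H$ equals $1$, $2$ or $4$, and $n$ is even, odd or odd. The nilpotent $e$ is regular in every block, and $\epsilon$ equals $(-1)^{m-1}$ on a block of size $m$. By \eqref{eq-q}, the wall is active exactly when it joins two blocks of size one with the same character. Where two different characters meet, the relation is $\gamma_H=-1$. At the remaining walls it is $\gamma_H=1$.

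We remove the sign by tensoring with the square root of $\prod(t_i-t_j)$, where $i$ has color $+$ and $j$ has color $-$. This gives:
\[
\cH_\bc\cong\cH^{\rm aff}_{r_+}\otimes\cH^{\rm aff}_{r_-}\otimes\C[\Z^r\rtimes\mathfrak S_r],
\]
where $\cH_m^{\rm aff}$ is the extended affine Hecke algebra of $GL(m)$ at $q=-1$. Its simple modules correspond to aperiodic multisegments of size $m$ \cite{AM}. Those of $\Z^r\rtimes\mathfrak S_r$ correspond to all multisegments of size $r$.
\end{proof}

\section{Proofs of the preliminary results}\label{sec-proofs}

\subsection{Finite generation and purity}\label{subsec-proof-purity}

\begin{proof}[Proof of Lemma~\ref{lem-coherent}]
Generate $M=\Gamma(Z,F)$ by a finite-dimensional $K$-stable subspace, and filter it by the order of differential operators. Then $\gr M$ is a finitely generated equivariant $\cO(T^*Z)$-module, supported on the singular support of $F$. So $F$ is admissible if and only if the invariants of positive degree act nilpotently on $\gr M$.

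By Hilbert's theorem, each isotypic component of $\gr M$ is finitely generated over $\cO(T^*Z)^K$, and each of its graded pieces is finitely generated over $\cO(Z)^K$. If $F$ is admissible, only finitely many of these pieces are nonzero, which gives finite generation. Conversely, suppose that the isotypic components of $M$ are finitely generated over $\cO(Z)^K$. Then the filtration on each of them is finite. So an invariant of positive degree acts nilpotently on the generators of $\gr M$, and hence on $\gr M$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-purity}]
Let $F=\IC(Y,\cM)$, and let $M$ be an isotypic component of $\Gamma(Z,F)$. Let $I\subset\cO(Z)^K$ be the prime ideal of $B$. If an invariant $g$ is not in $I$, then the $g$-power torsion of $F$ is a submodule with nowhere dense support in $\overline Y$, so it is zero. If $g$ vanishes on $B_2$, then $M[g^{-1}]$ is finitely generated over $\cO(Z)^K[g^{-1}]$ by Lemma~\ref{lem-coherent}. Taking $g$ with both properties, we see that $I^NM=0$ for some $N$.

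By Noether normalization, $\cO(Z)^K/I^N$ is finite over a polynomial subring $P$. No nonzero element of $P$ lies in $I/I^N$, so $M$ is torsion-free over $P$. The image of $B_2$ in $\operatorname{Spec}P$ has codimension at least two. Hence there are coprime nonzero $g_1,g_2\in P$ vanishing on it. Choose a finitely generated $P$-submodule $M_0\subset M$ with $M_0[g_i^{-1}]=M[g_i^{-1}]$ for $i=1,2$, and embed it in a free module $P^r$ of the same rank. Then:
\[
M\subset P[g_1^{-1}]^r\cap P[g_2^{-1}]^r=P^r .
\]
So $M$ is finitely generated, and Lemma~\ref{lem-coherent} applies.
\end{proof}

\subsection{Null covectors}\label{subsec-proof-null}
Let $e,\xi\in\fp_s$ commute, with $e$ nilpotent. We claim that:
\begin{equation}\label{eq-commuting}
(0,0)\in\overline{K_s^0(e,\xi)}\quad\Longleftrightarrow\quad\xi\text{ is nilpotent}.
\end{equation}
One direction is clear. For the other, the cocharacter of a normal triple through $e$ has nonnegative weights on the centralizer of $e$. It contracts $(e,\xi)$ to a pair $(0,\xi_0)$ with $\xi_0$ nilpotent, and a second cocharacter contracts $\xi_0$.

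\begin{proof}[Proof of Lemma~\ref{lem-null}]
The singular support of a sheaf consists of covectors $(g,\xi)$ conormal to the orbits, so that $\xi\in\fp_1\cap\Ad(g)\fp_2$. If $(g,\xi)$ is null, the invariant polynomials on $\fg$ show that $\xi$ is nilpotent. For the converse we may assume that $g=\exp(e)s$. Then $\xi$ is fixed by:
\[
\Ad(g)\theta_2\Ad(g)^{-1}\theta_1=\Ad(\exp2e)\circ\Ad(s^2)\theta_2\theta_1 .
\]
The right side is a Jordan decomposition, so $\xi\in\fp_s$ and $[e,\xi]=0$. Now apply \eqref{eq-commuting}.
\end{proof}

\subsection{Local systems on \texorpdfstring{$Y_\bc$}{Y}}\label{subsec-proof-clifford}
Let $U$ be the slice at $s\in S^\circ$. The semisimple part of any element of $U$ is conjugate to some $y\in U\cap\fa$. For such $y$, the algebra $\fg_{\exp(y)s}$ is the centralizer of $y$ in $\fg_S$. Hence:
\begin{equation}\label{eq-smaller}
\dim\fg_{\exp(y)s}<\dim\fg_S\quad\text{unless } y\in\fz_S .
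\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem-clifford}]
By \eqref{eq-jordan} and \eqref{eq-smaller}, the set $Y_\bc$ meets the slice in $U\cap(\fz_S\times N_SO)$, and $Y_\bc\cong K\times^{N_{S,O}}(S^\circ\times O)$. This and \eqref{eq-jordan} give (i).

Local systems on $Y_\bc$ are therefore local systems on the $N_{S,O}$-variety $S^\circ\times O$. The group $K_S$ acts trivially on $S^\circ$, and the local systems on $O$ form a semisimple category. So, as a local system for $K_S$, each of them decomposes canonically as $\bigoplus\cE_{\cL'}\boxtimes\cL'$, with $\cL'$ irreducible. The group $N_{S,O}$ permutes the summands, and the stabilizer of the summand for $\cL$ is $N_\bc$. An action of $N_\bc$ on this summand, extending that of $K_S$, is the same as a twisted structure on $\cE_\cL$. This proves (ii).
\end{proof}

The same proof shows that the functor $\cM_H$ of Section~\ref{subsec-wall} is fully faithful and preserves irreducibility.

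\subsection{A transverse curve}\label{subsec-proof-triple}
We use the notation of Section~\ref{subsec-wall}. Since $O$ is a cone, we have $Y_H=\C^*R$, of dimension $\dim R+1$.

Let $(e,h,f)$ be a normal triple with $e\in\overline{Y_H}$ and $\dim K_He=\dim R$. Let $\fs=e+\{y\in V: [f,y]=0\}$ be the Slodowy slice. Viewing $h$ as a cocharacter, we let $\C^*$ act on $\fs$ by:
\[
z*y=z^2\,h(z)^{-1}y .
\]
This action contracts $\fs$ to $e$, and the map $K_H\times\fs\to V$ is smooth. So $\fs\cap\overline{Y_H}$ has pure dimension one, and $\fs\cap Y_H$ is dense in it. Both sets are $\C^*$-stable. Therefore:
\begin{equation}\label{eq-curve}
\fs\cap Y_H=(\fs\cap\overline{Y_H})\setminus\{e\}\ \text{ is a nonempty finite union of $\C^*$-orbits.}
\end{equation}
This applies to any triple as in Lemma~\ref{lem-triple}, because then $e=\lim_{z\to0}z*x$ lies in $\overline{Y_H}$.

\begin{proof}[Proof of Lemma~\ref{lem-triple}]
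On $Y_H$, the square of a homogeneous invariant is a constant times a power of $Q$. So the zero set of $Q$ in the cone $\overline{Y_H}$ consists of nilpotent elements. It has dimension $\dim R$, and so it contains an orbit $K_He$ of that dimension. Complete $e$ to a normal triple. By \eqref{eq-curve}, the slice meets $Y_H$. Since $z*y\in z^2K_Hy$, it also meets $R$. Conjugating the triple, we may assume that the slice contains $x$.
\end{proof}

\section{Proof of Theorem \ref{thm-rank-one}}\label{sec-rank-one}

We keep the notation of Section~\ref{subsec-wall}. Isotypic components are taken with respect to $K_H$, unless we say otherwise.

\subsection{Polar coordinates}\label{subsec-polar}
Let $\Delta$ be the Laplacian of $Q$, and let $\Eu$ be the Euler vector field on $V$. Set:
\[
\eta=\Eu+\tfrac n2-1,\qquad\Omega=\eta^2-Q\Delta .
\]
Up to an additive constant, $\Omega$ is the Casimir operator of $\mathfrak{so}(V)$. It commutes with $Q$, $\Delta$ and $\eta$, and it acts on the quadric $\bS=\{Q=1\}$. Since $\eta Q=Q(\eta+2)$, induction gives:
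\begin{equation}\label{eq-capelli}
Q^N\Delta^N=\prod_{k=0}^{N-1}\big((\eta-2k)^2-\Omega\big).
\end{equation}

Let $C=\IC(R,\cL_R)$, a simple sheaf on $\bS$. It is supported on the fiber of $\bS\to\bS\git K_H$ through $a$. The map $y\mapsto\sqrt{1-Q(y)}\,a+y$, for $y\in\fq_S$, gives a slice at $a$, on which $C$ restricts to $\IC(O,\cL)$. So $C$ is admissible. By Lemma~\ref{lem-coherent}, the isotypic components of $\Gamma(\bS,C)$ are finite-dimensional. In particular, $\Omega$ acts locally finitely on this space.

In the same way, the $K_S$-isotypic components of $\Gamma(\fq_S,\IC(O,\cL))$ are finite-dimensional. They are modules over the $\mathfrak{sl}(2)$ generated by the quadratic form and the Laplacian of $\fq_S$. So the Euler field of $\fq_S$ has eigenvalues in $\frac12\dim\fq_S+\Z$. The pullback of $\cL$ under the scaling map $\C^*\times O\to O$ is the product of $\cL$ with a rank one local system on $\C^*$, by the decomposition in Section~\ref{subsec-proof-clifford}. We conclude that this rank one local system has monodromy $(-1)^{\dim\fq_S}$.

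Now let $\cE$ be a twisted local system on $\C^*a$. We put:
\[
F=\Gamma(V,F_H(\cE)),\qquad M=F[Q^{-1}].
\]
Then $F$ is the smallest submodule of $M$ with $F[Q^{-1}]=M$. The map $(r,y)\mapsto ry$ is a double cover $\C^*\times\bS\to\{Q\ne0\}$. Scaling identifies $\C^*\times R$ with $K_H\times^{K_S}(\C^*a\times O)$. By the previous paragraph, $\cE\boxtimes\cL$ then becomes $\cE'\boxtimes\cL_R$, for a local system $\cE'$ on $\C^*$. So $M$ is a direct summand of the direct image of $\cE'\boxtimes C$ under the double cover, that is, of:
\begin{equation}\label{eq-tensor}
\Gamma(\C^*,\cE')\otimes\Gamma(\bS,C).
\end{equation}
Here $Q=r^2$ and $\eta$ act on the first factor, and $\Omega$ acts on the second. By regularity, the first factor is $\C[r^{\pm1}]\otimes E_0$, with $E_0$ finite-dimensional and $\eta$-stable.

It follows that $\eta$ and $\Omega$ act locally finitely on $M$, so that we can apply entire functions to them. On each isotypic component, $\Omega$ has finitely many eigenvalues and $\eta$ has finite-dimensional generalized eigenspaces. We define:
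\[
\tau=e^{\pi i\eta},\qquad J=\cos\big(\pi\sqrt\Omega\,\big).
\]
The operator $e^{-2\pi i\Eu}$ is the monodromy $\varpi$ along the loops $e^{2\pi it}y$. We have shown that $\varpi=(-1)^{\dim\fq_S}\gamma$. With \eqref{eq-dim}, this gives:
\begin{equation}\label{eq-tau}
\tau^2=(-1)^n\varpi^{-1}=(-1)^{d_H+1}\gamma^{-1}.
\end{equation}

\subsection{The wave operator}
Let $\iota$ be the antipodal map of $\bS$.

\begin{lemma}\label{lem-wave}
The operator $J$ on $\Gamma(\bS,C)$ is a morphism of sheaves $C\to\iota^*C$. Its square is a scalar $c$, and $J=0$ if $c=0$. If $c\ne0$, then $w_H=2$.
\end{lemma}

\begin{proof}
Let $y$ be a linear function. The ring $\cO(\bS)$ is the direct sum of the spaces of harmonic polynomials of degree $\ell\ge0$, on which $\Omega=(\ell+\frac n2-1)^2$. Multiplication by $y$ changes $\ell$ by $\pm1$. Write $\omega'$ and $\omega$ for composition with $\Omega$ on the left and on the right. The parabola $(\omega,\omega')=(\nu^2,(\nu\pm1)^2)$ has equation $D=0$, where:
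\[
D=(\omega'-\omega)^2-2(\omega'+\omega)+1 .
\]
So the differential operator $Dy$ acts by zero on $\cO(\bS)$. Hence it is zero, and it acts by zero on $C$.

The entire function $\cos\pi\sqrt{\omega'}+\cos\pi\sqrt\omega$ vanishes on the parabola, so it is divisible by $D$. Apply this to $y$, viewed as a map between finite-dimensional $\Omega$-stable subspaces of $\Gamma(\bS,C)$. We get $Jy+yJ=0$. Also, $J$ commutes with $K_H$ and with $\mathfrak{so}(V)$. The linear functions and $\mathfrak{so}(V)$ generate the differential operators on $\bS$, so $J$ is a morphism $C\to\iota^*C$. The second assertion is Schur's lemma.

Suppose that $c\ne0$. Then $-R=R$ and $\iota^*\cL_R\cong\cL_R$. By uniqueness of the Jordan decomposition, some $k\in K_H$ satisfies $ka=-a$ and $kO=-O=O$. The map $-k$ preserves $a+O$ and the class of $\cL$. Scaling $O$ by $-1$ also preserves this class. Hence $k\in N_\bc$, and $w_H=2$.
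\end{proof}

By \eqref{eq-tensor}, we have $J^2=c$ on $M$ as well, and $J=0$ on $M$ if $c=0$. The scalar $c$ does not depend on $\cE$.

\subsection{A criterion for admissibility}

\begin{prop}\label{prop-criterion}
\textup{(i)} The sheaf $F_H(\cE)$ is admissible if and only if $\tau+\tau^{-1}=2J$ on $M$.

\textup{(ii)} If $\cE$ has rank one and $F\ne M$, then $F_H(\cE)$ is admissible.
\end{prop}

\begin{proof}
Let $M'\subset M$ consist of the vectors killed by a power of $\Delta$. It is an equivariant $D$-submodule, because $\operatorname{ad}\Delta$ is locally nilpotent. We first show that:
\begin{equation}\label{eq-Mprime}
F_H(\cE)\text{ is admissible}\quad\Longleftrightarrow\quad F\subset M'.
\end{equation}
If the sheaf is admissible, Lemma~\ref{lem-coherent} shows that on each isotypic component of $F$ the real parts of the eigenvalues of $\eta$ are bounded below. As $\Delta$ lowers them by two, we get $F\subset M'$. Conversely, by \eqref{eq-capelli}, every joint eigenvalue of $(\eta,\Omega)$ on $M'$ has the form $(2k\pm\sqrt\omega,\omega)$ with $k\ge0$. On an isotypic component, only finitely many $\omega$ occur. So this component of $M'$ lies in the tensor product of $r^{-N}\C[r]\otimes E_0$, for some $N$, with a finite-dimensional space. It is therefore finitely generated over $\C[Q]$. This proves \eqref{eq-Mprime}.

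Consider the entire function:
\[
\Phi(\eta,\omega)=\cos\pi\eta-\cos\pi\sqrt\omega=-2\sin\tfrac\pi2(\eta+\sqrt\omega)\,\sin\tfrac\pi2(\eta-\sqrt\omega).
\]
For a finite set $I\subset\Z$, the second expression shows that:
\begin{equation}\label{eq-factor}
\Phi=\Psi_I\cdot\prod_{k\in I}\big((\eta-2k)^2-\omega\big),
\end{equation}
where $\Psi_I$ is entire and vanishes only on the curves $(\eta-2k)^2=\omega$ with $k\in\Z\setminus I$. The equation in (i) says that $\Phi(\eta,\Omega)=0$ on $M$.

Suppose that $F\subset M'$. By \eqref{eq-capelli} and \eqref{eq-factor}, $\Phi(\eta,\Omega)$ kills $F$. It commutes with $Q$, so it kills $M$.

Suppose instead that $\Phi(\eta,\Omega)=0$, and let $v\in M$. The vector $v$ lies in a finite-dimensional subspace stable under $\eta$ and $\Omega$. For $I=\{-N,\dots,N\}$ with $N$ large, $\Psi_I(\eta,\Omega)$ is invertible on this subspace. So the product in \eqref{eq-factor} kills $v$. Multiplying by $Q^N$ shifts $I$ to $\{0,\dots,2N\}$. Since $Q$ is invertible on $M$, equation \eqref{eq-capelli} gives $\Delta^{2N+1}Q^Nv=0$. Thus $M'[Q^{-1}]=M$, and $F\subset M'$ by minimality. This proves (i).

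In (ii), $F$ is simple, and it lies in every nonzero equivariant submodule of $M$. If the sheaf is not admissible, then $M'=0$ by \eqref{eq-Mprime}. So $Q\Delta$ is injective on $F$. It acts locally finitely, so it is bijective. Then $QF=F$, and $F=M$.
\end{proof}

\subsection{Equations for the monodromy}\label{subsec-equations}
We now prove parts (ii) and (iii) of the theorem with a number $q$ in place of $q_H$. We identify $q$ in the next subsection.

Suppose that $c=0$. The criterion reads $\tau^2=-1$. By \eqref{eq-tau}, this is the equation $\gamma=(-1)^{d_H}$. In this case we set $q=1$.

Suppose that $c\ne0$. Then $w_H=2$, and we pick any lift $\hat s_H$. On $M$, both $\tau$ and $J$ anticommute with the linear functions $y$, and commute with $\Delta$ and $K_H$. They therefore anticommute with the constant vector fields $[\Delta,y]$. So $u=\tau J$ is an automorphism of the equivariant $D$-module $M$, natural in $\cE$. The functor $\cE\mapsto M$ is fully faithful, so we may view $u$ as a natural automorphism of finite-dimensional $\C[T^{\pm1}]$-modules.

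We claim that $uT$ is a constant. Since $u^2=c\tau^2$, equation \eqref{eq-tau} shows that $(uT)^2$ is a nonzero constant. On the modules where $T$ has the single eigenvalue $t$, the operator $uT$ is given by a power series in $T-t$. So it is a scalar, which could still depend on $t$. Now tensor $\cE$, and hence $M$, with the rank one module $Q^\mu\cO$, where $\mu\in\C$. This shifts $\eta$ by $2\mu$ and leaves $\Omega$ unchanged. So it multiplies $u$ by $e^{2\pi i\mu}$, while it multiplies $T$ by $e^{-2\pi i\mu}$. This proves the claim.

Multiplying the criterion by $c\tau$, we can rewrite it as:
\[
u^2-2cu+c=0 .
\]
Let $u_1,u_2$ be the roots, and set $q=-u_1/u_2$. Since $u_1+u_2=2c\ne0$, we have $q\ne1$. Rescale $\hat s_H$ so that $T=u_1u^{-1}$. The criterion becomes $(T-1)(T+q)=0$. Exchanging the roots gives the same statement for $q^{-1}$. For a given $q\ne1$ the lift is unique, because no scalar other than $1$ preserves the set $\{1,-q\}$.

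We record two consequences, valid in both cases.
\begin{enumerate}
\item[(a)] At most $w_H$ twisted local systems of rank one give admissible sheaves.
\item[(b)] For each of them, $(-1)^{n+1}\varpi\in\{q,q^{-1}\}$.
\end{enumerate}
Indeed, $\tau^2=-1$ in the first case. In the second case, $\tau^2=u_j^2/c=-q^{\pm1}$, because $c=u_1u_2$. So (b) follows from \eqref{eq-tau}.

\subsection{Computing the parameter}
Let $\cE$ have rank one, and write $\cM=\cM_H(\cE)$. Then $\varpi$ is a scalar. Consider the $\C^*$-orbit of $x$ in the slice $\fs$ of Section~\ref{subsec-proof-triple}. Since $Q(z*x)=z^4$, the stabilizer of $x$ has order $m\in\{1,2,4\}$. Let $\delta$ be the monodromy of $\cM$ along the loop $e^{2\pi it/m}*x$, $0\le t\le1$. We claim that:
\begin{equation}\label{eq-unclean}
\text{if $1$ is an eigenvalue of $\delta$, then $F_H(\cE)$ is admissible.}
\end{equation}
The map $K_H\times\fs\to V$ is smooth, so restriction to $\fs$ commutes with IC-extension and with inverting $Q$. By \eqref{eq-curve}, the restrictions of $F$ and $M$ are the IC-extension and the direct image of a local system on a curve punctured at $e$. These agree only if no branch has monodromy with eigenvalue $1$. As $\delta$ is the monodromy of one branch, \eqref{eq-unclean} follows from Proposition~\ref{prop-criterion}(ii).

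If $m=1$, the loop is $e^{4\pi it}\exp(-2\pi ith)x$. So $\delta$ is the scalar $\varpi^2e^{-2\pi i\chi(h)}=\gamma^2e^{-2\pi i\chi(h)}$. It equals $1$ for $2w_H$ choices of $\cE$, which contradicts (a). So $m$ is even, which means that $\epsilon x=x$.

The path $\exp(\pi ith)x$ is now a loop in $R$. Its monodromy on $\cM$ is $\ell=e^{\pi i\chi(h)}\epsilon$, and we have $\delta^{m/2}=\varpi\ell^{-1}$. Since $\cL_R$ is a summand of $\cM|_R$, the number $\lambda=\varepsilon e^{\pi i\chi(h)}$ is an eigenvalue of $\ell$. So $\delta$ has an eigenvalue $\zeta$ with:
\[
\zeta^{m/2}=\varpi\lambda^{-1}.
\]
Tensoring $\cE$ with $Q^\mu\cO$ multiplies $\zeta$ by $e^{-8\pi i\mu/m}$ and $\varpi$ by $e^{-4\pi i\mu}$. So we can choose $\cE$ with $\zeta=1$ and $\varpi=\lambda$. By \eqref{eq-unclean}, the resulting sheaf is admissible. By (b), we get:
\[
q_H=(-1)^{n+1}\lambda\in\{q,q^{-1}\}.
\]
The set $\{q,q^{-1}\}$ depends only on $c$. Together with Section~\ref{subsec-equations}, this proves all parts of Theorem~\ref{thm-rank-one}.\qed

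\section{Proof of the main theorem}\label{sec-main}

By Lemma~\ref{lem-null}, we may replace nilpotence of the singular support by admissibility.

\subsection{Reduction to rank one}
We prove part (i). Let $F=\IC(Y_\bc,\cM(\cE))$ and $B=p(S)$. By (S1), $B$ is closed and irreducible. Every component of $Y_\bc$ has dense image in it.

In the slice at a point of $S^\circ$, the sheaf $F$ is the product of a constant sheaf on $\fz_S$ with a sum of conjugates of $\IC(O,\cL)$. So $F$ is admissible over $p(S^\circ)$.

Call a point $s$ of a wall $H$ \emph{general} if $s\in H^\circ$ and $K_s=K_H$. Let $B_2\subset B$ be the image of the set of points of walls which are not general. It is closed of codimension at least two. Let $b\in B$ lie outside $p(S^\circ)\cup B_2$. Then all preimages of $b$ in $S$ are general points of walls.

The source of \eqref{eq-cover} maps to $S/W_\bc$, which is finite over $B$. Over a small neighborhood of $b$, it is therefore a disjoint union of pieces, one for each $W_\bc$-orbit in $S\cap p^{-1}(b)$. Accordingly, $F$ is a direct sum over this neighborhood. The piece for $s\in H$ is:
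\[
K\times^{N_\bc\cap K_H}\big((D\cap S^\circ)\times O\big),
\]
where $D$ is a small neighborhood of $s$ in $S$. In the slice at $s$, the point $(\exp(z)s,e)$ of this piece maps to $z+e\in\fz_H\oplus V$. So the corresponding summand of $F$ is the restriction to the slice of:
\[
\cO_{\fz_H}\boxtimes F_H(\cE_H),
\]
where $\cE_H$ is the restriction of $\cE$ to a punctured disk in the direction $a$, extended to $\C^*a$. The singular support of $F_H(\cE_H)$ is stable under dilations of $V$. Hence the summand is admissible if and only if $F_H(\cE_H)$ is. By Theorem~\ref{thm-rank-one}, this holds if and only if $\cE$ satisfies the relation \eqref{eq-relations} for $H$.

Every wall occurs for some $b$. So if $F$ is admissible, then $\cE$ is an $\cH_\bc$-module. Conversely, if $\cE$ is an $\cH_\bc$-module, then $F$ is admissible over $B\setminus B_2$, and hence admissible by Proposition~\ref{prop-purity}.

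\subsection{The support of a character sheaf}
We prove part (ii). A similar analysis of supports for graded Lie algebras is carried out in \cite{LTVX}.

Let $F$ be a character sheaf. Its support contains a closed orbit, and so it meets $A$. Choose a point of this intersection for which $\dim\fg_s$ is minimal, and let $S$ be the layer such that $S^\circ$ contains it.

Consider the slice at any $s\in S^\circ$. We take it of the form $U_1\times U_2\subset\fz_S\times\fq_S$, with $U_1$ a ball. By \eqref{eq-smaller} and minimality, the support of $F$ in the slice lies in $U_1\times\cN_S$. The group $K_s^0$ acts trivially on $\fz_S$, so null covectors vanish on $\fz_S$. By \cite[Proposition~5.4.5]{KS}, $F$ is the product of a constant sheaf on $U_1$ with an admissible sheaf $C_s$ supported on $\cN_S$. The class of $C_s$ is locally constant in $s$, and $S^\circ$ is connected. So the support of $C_s$ is nonempty, independent of $s$, and $N_S$-stable.

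Let $O$ be a $K_S$-orbit which is open in this support. Then $Y=K\cdot\exp(O)S^\circ$ is open in the support of $F$, and $F$ is given on $Y$ by a local system $\cM$. Since $F$ is simple, $\cM$ is irreducible and $F=\IC(Y,\cM)$. By Lemma~\ref{lem-clifford}(ii), we have $\cM=\cM(\cE)$ for a datum $\bc=(S,O,\cL)$ and an irreducible $\cE$. Now $\IC(O,\cL)$ is a direct summand of $C_s$, so $\bc$ is biorbital. By part (i), $\cE\in\Irr\cH_\bc$.

Conversely, each $\cE\in\Irr\cH_\bc$ gives a simple sheaf by Lemma~\ref{lem-clifford}, and this sheaf is admissible by part (i). If two pairs $(\bc,\cE)$ and $(\bc',\cE')$ give isomorphic sheaves, then $Y_\bc$ meets $Y_{\bc'}$. By Lemma~\ref{lem-clifford}, the data are conjugate, and if they are equal then $\cE\cong\cE'$.

\subsection{The structure of \texorpdfstring{$\cH_\bc$}{H}}
It remains to prove part (iii). Let $\widetilde S^\circ\subset\widetilde S$ be the complement of all the hyperplanes of Section~\ref{subsec-algebra}, and let $\widetilde S^{\rm a}$ be the complement of the active ones. The fundamental group of $\widetilde S^{\rm a}/W^0_\bc$ is the Artin group $\operatorname{Art}(W^0_\bc)$, with the half-turns around the faces of the chamber as its standard generators $\sigma_j$ \cite{N,vdL}. The chamber is contractible and $\Gamma_\bc$-stable. So the $\widetilde W_\bc$-equivariant fundamental group of $\widetilde S^{\rm a}$ is:
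\[
B'=\operatorname{Art}(W^0_\bc)\rtimes\Gamma_\bc .
\]

The group $\Pi=\pi_1(\widetilde S^\circ)$ is a normal subgroup of $\widehat B_\bc$. Its abelianization is free on the meridians of the hyperplanes. So there is a character $\psi:\Pi\to\{\pm1\}$ which sends a meridian above $H$ to $(-1)^{d_H}$. It is invariant under conjugation by $\widehat B_\bc$. Let $\Pi_0$ be the kernel of $\Pi\to\pi_1(\widetilde S^{\rm a})$. It is generated by the meridians of the hyperplanes which are not active. Imposing the second family of relations \eqref{eq-relations} amounts to replacing $\widehat B_\bc$ by:
\[
\widehat B'=\widehat B_\bc\big/\{\psi(y)\,y: y\in\Pi_0\}.
\]
This is a central extension of $B'$ by $\C^*$.

Let $\cT\subset\widehat B_\bc$ be the set of the elements $T_H$, for all active walls and all paths. By the uniqueness in Theorem~\ref{thm-rank-one}(iii), we have $\hat w\hat s_H\hat w^{-1}=\hat s_{wH}$ for $\hat w\in\widehat W_\bc$. So $\cT$ is stable under conjugation.

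Suppose that $T,T'\in\cT$ have the same image in $B'$. Then they give the same reflection in $\widetilde W_\bc$, so they are half-turns around the same hyperplane. Hence $T'=yTy^{-1}$ for some $y\in\Pi$. The commutator $T^{-1}T'$ lies in $\Pi_0$, and $\psi$ is trivial on it by invariance. So $T$ and $T'$ have the same image in $\widehat B'$.

Each conjugate of a generator $\sigma_j$ thus has a distinguished lift to $\widehat B'$, and these lifts are compatible with conjugation. Let $T_j$ be the lift of $\sigma_j$. Every braid relation can be written as $b\sigma_jb^{-1}=\sigma_k$, with $b$ a word in the generators. So the $T_j$ satisfy the braid relations. For the same reason, they are permuted by the preimage $\widehat\Gamma\subset\widehat B'$ of $\Gamma_\bc$. Therefore:
\[
\widehat B'=\operatorname{Art}(W^0_\bc)\rtimes\widehat\Gamma .
\]
The first family of relations \eqref{eq-relations} consists of the conjugates of $(T_j-1)(T_j+q_j)=0$. Taking for $\kappa$ a cocycle of the central extension $\widehat\Gamma$, we obtain part (iii). Theorem~\ref{thm-main} is proved.\qed

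\begin{thebibliography}{LTVX}

\bibitem[AM]{AM} S. Ariki and A. Mathas, The number of simple modules of the Hecke algebras of type $G(r,1,n)$, Math. Z. {\bf 233} (2000), 601--623.

\bibitem[B]{B} N. Bourbaki, {\it Groupes et alg\`ebres de Lie, Chapitres IV--VI}, Hermann, Paris, 1968.

\bibitem[CVX]{CVX} T.-H. Chen, K. Vilonen and T. Xue, Springer correspondence for the split symmetric pair in type $A$, Compos. Math. {\bf 154} (2018), 2403--2425.

\bibitem[Gi]{Gi} V. Ginzburg, Admissible modules on a symmetric space, Ast\'erisque {\bf 173--174} (1989), 199--255.

\bibitem[Gr]{Gr} M. Grinberg, A generalization of Springer theory using nearby cycles, Represent. Theory {\bf 2} (1998), 410--431.

\bibitem[Gro]{Gro} I. Grojnowski, {\it Character sheaves on symmetric spaces}, Ph.D. thesis, MIT, 1992.

\bibitem[GVX]{GVX} M. Grinberg, K. Vilonen and T. Xue, Nearby cycle sheaves for symmetric pairs, arXiv:1805.02794.

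\bibitem[He]{He} A. Henderson, {\it Character sheaves on symmetric spaces}, Ph.D. thesis, MIT, 2001.

\bibitem[HS]{HS} A. G. Helminck and G. W. Schwarz, Orbits and invariants associated with a pair of commuting involutions, Duke Math. J. {\bf 106} (2001), 237--279.

\bibitem[Ka]{Ka} P. I. Katsylo, Sections of sheets in a reductive algebraic Lie algebra, Math. USSR-Izv. {\bf 20} (1983), 449--458.

\bibitem[KR]{KR} B. Kostant and S. Rallis, Orbits and representations associated with symmetric spaces, Amer. J. Math. {\bf 93} (1971), 753--809.

\bibitem[KS]{KS} M. Kashiwara and P. Schapira, {\it Sheaves on manifolds}, Springer-Verlag, Berlin, 1990.

\bibitem[L1]{L1} G. Lusztig, Intersection cohomology complexes on a reductive group, Invent. Math. {\bf 75} (1984), 205--272.

\bibitem[L2]{L2} G. Lusztig, Character sheaves I--V, Adv. Math. {\bf 56}, {\bf 57}, {\bf 59}, {\bf 61} (1985--1986).

\bibitem[L3]{L3} G. Lusztig, From groups to symmetric spaces, arXiv:0908.4414.

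\bibitem[Li]{Li} W. Liu, Bi-orbital sheaves and affine Hecke algebras at roots of unity, arXiv:1911.11587.

\bibitem[Lo]{Lo} I. Losev, Finite-dimensional quotients of Hecke algebras, Algebra Number Theory {\bf 9} (2015), 493--502.

\bibitem[LS]{LS} T. Levasseur and J. T. Stafford, Invariant differential operators on the tangent space of some symmetric spaces, Ann. Inst. Fourier {\bf 49} (1999), 1711--1741.

\bibitem[LTVX]{LTVX} W. Liu, C.-C. Tsai, K. Vilonen and T. Xue, Cuspidal character sheaves on graded Lie algebras, arXiv:2409.04030.

\bibitem[Lu]{Lu} D. Luna, Slices \'etales, M\'em. Soc. Math. France {\bf 33} (1973), 81--105.

\bibitem[MV]{MV} I. Mirkovi\'c and K. Vilonen, Characteristic varieties of character sheaves, Invent. Math. {\bf 93} (1988), 405--418.

\bibitem[N]{N} Nguyen Viet Dung, The fundamental groups of the spaces of regular orbits of the affine Weyl groups, Topology {\bf 22} (1983), 425--435.

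\bibitem[R]{R} R. W. Richardson, Orbits, invariants, and representations associated to involutions of reductive groups, Invent. Math. {\bf 66} (1982), 287--312.

\bibitem[Sh]{Sh} T. Shoji, Springer correspondence for symmetric spaces, arXiv:1909.06744.

\bibitem[Sn]{Sn} D. M. Snow, Reductive group actions on Stein spaces, Math. Ann. {\bf 259} (1982), 79--97.

\bibitem[vdL]{vdL} H. van der Lek, {\it The homotopy type of complex hyperplane complements}, Ph.D. thesis, Nijmegen, 1983.

\bibitem[VX]{VX} K. Vilonen and T. Xue, Character sheaves for classical symmetric pairs, with an appendix by D. Stanton, Represent. Theory {\bf 26} (2022), 1097--1144.

\end{thebibliography}
\end{document}
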